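\documentclass[11pt]{amsart}
\usepackage[letterpaper,margin=1.05in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\Q}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\T}{\mathcal T}
\newcommand{\W}{\mathcal W}
\newcommand{\V}{\mathbf V}
\newcommand{\op}{\mathrm{op}}
\newcommand{\sHom}{\underline{\operatorname{Hom}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fun}{Fun}
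\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\PsPerf}{PsPerf}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Calk}{Calk}
\DeclareMathOperator{\Cauchy}{Cauchy}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator*{\colim}{colim}
\setlist[enumerate]{leftmargin=*,label=\textup{(\roman*)}}
\title[Punctures and smooth compactifications]{Categorical punctures and the gluing of smooth compactifications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove a noncommutative analogue of Artin's theorem on formal modifications.
A smooth dg category and a proper dg category each have a puncture, on which the derived category of the ground ring acts.
If the first is twisted Calabi--Yau and the second is Gorenstein and pseudo-smooth, then every linear equivalence of their punctures glues them to a smooth and proper dg category.
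Every smooth categorical compactification with Serre-invariant kernel arises from a unique such gluing.
In particular, for a twisted Calabi--Yau category the existence of such a compactification depends only on the puncture.
The proof determines the Cauchy objects on the puncture of an arbitrary smooth compactification, and removes the restriction on the support from Gao's solid comparison theorem.
As an application, the weakly crepant categorical resolutions of a projective Gorenstein scheme over a perfect field, together with their kernels, depend only on its dg singularity category.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A compactification of a smooth variety has an open part and a formal part, which meet along the punctured neighborhood of the boundary.
For the projective line this decomposition reads
\[
 \Perf(\mathbb P^1)\simeq\Perf(k[x])\times_{\Perf(k((x^{-1})))}\Perf(k[[x^{-1}]]).
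\]
Formal descent gives similar descriptions of other schemes \cite{BL,HPV}.
Artin's theorem is the corresponding existence statement: a modification of the formal part can be attached to the unchanged open part, and the result is an algebraic space \cite{Artin}.

The categorical counterpart of a compactification is an exact sequence of dg categories
\begin{equation}\label{eq:sequence}
 \T\xrightarrow{\ \iota\ }\cC\xrightarrow{\ q\ }\B
\end{equation}
in which $\cC$ is smooth and proper and $\T$ has a classical generator \cite{EfimovFinite}.
The quotient $\B$ is then smooth and the kernel $\T$ is proper.
Kontsevich asked whether every dg category of finite type has such a smooth compactification, and Efimov found a counterexample \cite{EfimovHodge}.
Efimov also showed that the puncture can be computed from either end of~\eqref{eq:sequence}: the singularity category $\PsPerf(\T)/\T$ is equivalent to a category constructed from $\B$ alone \cite[Theorem~3.2]{EfimovInfinity}.
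His construction recovers Rabinowitz Fukaya categories \cite{GGV}, and it is compared with singularity categories of Koszul duals in \cite{GaoGao}.
Gao refined the puncture by recording profinite families of morphisms \cite{Gao}.
He proved solid Serre duality when $\T$ is invariant under the Serre functor, and found the Cauchy objects when the boundary is a Cartier divisor or a smooth subscheme.

These results describe the puncture of a category that is already given.
We consider the converse question.
Suppose that a smooth category $\B$ and a proper category $\T$ have equivalent punctures.
Are they the two ends of a smooth compactification?
There is no ambient space in which to apply descent.
One has to prove that the glued category has finite mapping complexes, a generator, and a finite resolution of its diagonal.

We answer this question for Serre-invariant kernels, over any commutative ring $k$.
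The answer is positive when the equivalence respects families of morphisms, and the gluing can fail when it does not.

\subsection{Gluing along the puncture}

Put $\V=\D(k)$.
For a dg category $\A$, let $\V\otimes\A$ be the category generated under finite cofibers, shifts and retracts by objects $V\boxtimes a$, with
\[
 \Hom(V\boxtimes a,W\boxtimes a')=\Hom_k(V,W)\otimes_k\A(a,a').
\]
There is a $\V$-linear functor to right modules,
\begin{equation}\label{eq:assembly}
 \alpha_\A:\V\otimes\A\longrightarrow\D(\A),\qquad V\boxtimes a\longmapsto V\otimes_k\A(-,a).
\end{equation}
It is fully faithful if $\A$ is proper and is a localization if $\A$ is smooth.
We define the punctures of a smooth category $\B$ and a proper category $\T$ by
\begin{equation}\label{eq:punctures}
 \K(\B)=\ker\alpha_\B,\qquad \cS(\T)=\D(\T)/(\V\otimes\T).
\end{equation}
Both carry an action of $\V$.
The inclusion of $\K(\B)$ has a right adjoint $\partial$, whose restriction to $\B$ is restriction to infinity.
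We regard $\Hom(X,V\otimes Y)$ as the complex of families of morphisms with coefficients in $V$.
Gao's profinite families correspond to taking for $V$ the locally constant functions on a profinite set.

A smooth compactification~\eqref{eq:sequence} is \emph{crepant} if the Serre functor satisfies $S_\cC(\T)=\T$.
Examples are $\Perf_Z(X)\to\Perf(X)\to\Perf(X\setminus Z)$, for $X$ smooth and proper and $Z$ closed with quasi-compact complement.
A smooth category is \emph{twisted Calabi--Yau} if its inverse dualizing bimodule is invertible.
A proper category is \emph{Gorenstein} if it has a Serre autoequivalence.
We call it \emph{pseudo-smooth} if its diagonal lies in the thick subcategory generated by exterior products of pseudo-perfect modules.
Over a perfect field, every projective scheme and every finite-dimensional algebra has a pseudo-smooth category of perfect complexes.

\begin{theorem}\label{thm:gluing}
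Let $k$ be a commutative ring.
\begin{enumerate}
\item Let $\B$ be smooth and twisted Calabi--Yau, let $\T$ be proper, Gorenstein and pseudo-smooth, and let $\varphi:\K(\B)\to\cS(\T)$ be a $\V$-linear equivalence.
Then the fiber product
\begin{equation}\label{eq:glued}
 \cC_\varphi=\B\times_{\cS(\T)}\PsPerf(\T),
\end{equation}
formed using $\varphi\partial$, is smooth and proper.
It is a crepant compactification of $\B$ with kernel $\T$.
\item Every crepant compactification is obtained in this way from a triple $(\B,\T,\varphi)$ as in \textup{(i)}, and this triple is unique up to equivalence.
\end{enumerate}
\end{theorem}

By (ii), each hypothesis in (i) is necessary.
The theorem allows either end of~\eqref{eq:sequence} to be exchanged for another category with the same puncture.

\begin{corollary}\label{cor:local}
Let $\B,\B'$ be smooth and twisted Calabi--Yau, and let $\T,\T'$ be proper, Gorenstein and pseudo-smooth.
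\begin{enumerate}
\item A $\V$-linear equivalence $\K(\B)\simeq\K(\B')$ induces a bijection between the equivalence classes of crepant compactifications of $\B$ and of $\B'$, preserving their kernels.
\item A $\V$-linear equivalence $\cS(\T)\simeq\cS(\T')$ induces a bijection between the equivalence classes of Serre-invariant full embeddings of $\T$ and of $\T'$ into smooth proper categories, preserving their quotients.
\end{enumerate}
\end{corollary}

The proof has three steps.
We first show that every object of $\B$ extends across the boundary up to retracts, using Theorem~\ref{thm:intro-finite} below.
We then compute families of morphisms in $\cC_\varphi$ from its two projections.
One computation commutes with sums of coefficients and the other with products, so the mapping complexes are perfect.
Finally, Theorem~\ref{thm:smoothness} shows that the smoothness of an extension can be read from its two ends and the comparison of their punctures.
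The first and third steps hold without Serre invariance.
The second uses it, and we do not classify the compactifications that are not crepant.

\subsection{Cauchy objects on the puncture}

The categories~\eqref{eq:punctures} contain objects of infinite rank.
We call an object $Y$ \emph{finite} if evaluation
\begin{equation}\label{eq:finite}
 \Hom(X,\Hom_k(V,W)\otimes Y)\longrightarrow\Hom(V\otimes X,W\otimes Y)
\end{equation}
is an equivalence for every object $X$ and all $V,W\in\V$.
This is the Cauchy condition of \cite[Definition~3.3]{Gao}, with ind-pro perfect complexes as coefficients.

\begin{theorem}\label{thm:intro-finite}
If $\T$ is proper and pseudo-smooth, then the full subcategory of finite objects of $\cS(\T)$ is $\PsPerf(\T)/\T$.
This applies to the kernel of every smooth compactification.
\end{theorem}

The argument also applies to Gao's solid Cauchy completion.
Let $X$ be smooth and proper over $\mathbb F_p$, let $Z\subseteq X$ be closed, and let $\mathcal H$ be the stable idempotent-complete envelope of the solid completion of $\Perf(X)$ along $\Perf_Z(X)$.
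Gao constructs a fully faithful enriched functor
\begin{equation}\label{eq:gao}
 \iota_{\mathrm{form}}:\Perf(\widehat X_Z)/\Perf_Z(X)\longrightarrow\Cauchy\bigl(\mathcal H/\Perf_Z(X)\bigr).
\end{equation}
He shows that it is an equivalence if $Z$ is an effective Cartier divisor or is smooth \cite[Theorem~1.3]{Gao}.

\begin{corollary}\label{cor:solid}
The functor~\eqref{eq:gao} is an equivalence for every closed subscheme $Z$.
\end{corollary}

\subsection{Crepant categorical resolutions}

A categorical resolution of a projective scheme $X$ is a fully faithful functor $\pi^*:\Perf(X)\to\cC$ with $\cC$ smooth and proper.
Restricted Yoneda gives $\pi_*:\cC\to\D^b_{\mathrm{coh}}(X)$.
The resolution is \emph{weakly crepant} if $\pi^*$ is also right adjoint to $\pi_*$ \cite{Kuznetsov}.
We do not require an action of $\Perf(X)$ on $\cC$.

\begin{theorem}\label{thm:resolutions}
Let $X$ and $Y$ be projective Gorenstein schemes over a perfect field.
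A dg equivalence between the idempotent completions of their singularity categories induces a bijection between their weakly crepant categorical resolutions, up to equivalence.
Corresponding resolutions have equivalent kernels $\ker\pi_*$ and equivalent quotients by the perfect complexes.
Either scheme may be replaced by a finite-dimensional Iwanaga--Gorenstein algebra.
\end{theorem}

No compatibility with families is assumed here, because in this setting the grading determines them.
The schemes may have different dimensions, and the equivalence need not come from any geometric correspondence.

The quotients in Theorem~\ref{thm:resolutions} are the relative singularity categories studied by Burban--Kalck and Kalck--Yang \cite{BK,KY}.
Those works compare the singularity category with the quotient of a given resolution; we construct the resolution from the quotient.
Resolutions whose kernels are generated by spherical objects were found for nodes in \cite{KS,Cattani} and for even-dimensional cusps in \cite{Fietz}; see also \cite{Crossley}.
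Fietz points out that it is not known which singularities admit them.
By Theorem~\ref{thm:resolutions}, this property of weakly crepant resolutions depends only on the singularity category.
Example~\ref{ex:ade} verifies it for all simple singularities of even dimension.

\subsection*{Conventions}
A category is a $k$-linear idempotent-complete stable $\infty$-category, equivalently a dg category up to Morita equivalence.
All operations are derived, and gradings are cohomological.
We regard $\V$ and module categories as small in a larger universe.
Thus $\V\otimes\A$ is the tensor product of small categories, which preserves exact sequences in each variable.

Quotients are idempotent completed.
If $Y\in\A/\mathcal N$, then $Y\oplus Y[1]$ is the image of an object of $\A$.
Mapping complexes in the quotient fit into Drinfeld's cofiber sequence \cite{Drinfeld}
\begin{equation}\label{eq:drinfeld}
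 \A(-,a')\otimes_{\mathcal N}\A(a,-)\longrightarrow\A(a,a')\longrightarrow(\A/\mathcal N)(a,a').
\end{equation}

We write $h_a=\A(-,a)$ and $\ell_a=\A(a,-)$, and $\Delta_\A$ for the diagonal bimodule.
The exterior product of a left module $N'$ and a right module $N$ is the bimodule $N'\boxtimes N$.
The $k$-linear dual is $(-)^*$ and the bimodule dual is $(-)^!$.
A module is \emph{pseudo-perfect} if its values lie in $\Perf(k)$.
A category is \emph{locally proper} if its mapping complexes are perfect, \emph{proper} if it also has a classical generator, and \emph{smooth} if its diagonal is perfect.
A Serre autoequivalence $S$ includes an equivalence of bimodules $\A(a,a')^*\simeq\A(a',Sa)$.
If $\A$ is locally proper and has one, then tensor--Hom adjunction gives
\begin{equation}\label{eq:serre}
 \Hom_\A(M,V\otimes h_a)\simeq\Hom_k(M(S^{-1}a),V)\qquad(M\in\D(\A),\ V\in\V).
\end{equation}

\subsection*{Structure of the paper}
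In \S~\ref{sec:coefficients}, we describe the coefficient enrichment and the bar filtration.
In \S~\ref{sec:punctures}, we compute morphisms in the two punctures, and in \S~\ref{sec:finite}, we determine the finite objects.
We prove the smoothness criterion in \S~\ref{sec:smoothness} and the gluing theorem in \S~\ref{sec:gluing}.
In \S~\ref{sec:resolutions}, we treat categorical resolutions, and in \S~\ref{sec:examples}, we give examples.

\section{Coefficients and bar filtrations}\label{sec:coefficients}

We express an action of $\V$ as an enrichment and then recall the nilpotence argument used in \S\S~\ref{sec:finite} and~\ref{sec:smoothness}.

\subsection{Families of morphisms}

A \emph{$\V$-category} is a category with an action of $\V$ that is exact in each variable and extends the action of $\Perf(k)$.
No compatibility with infinite sums is imposed.

Let $\W=\Ind(\V^\op)$, viewed as the category of exact functors on $\V$.
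Since $\V^\op$ is the category of pro-objects in $\Perf(k)$, the objects of $\W$ are ind-pro perfect complexes.
Put
\[
 P_V=\Hom_k(V,-),\qquad \delta U=U\otimes_k(-),\qquad \Gamma H=H(k).
\]
The $P_V$ are the compact objects, and $\delta$ is symmetric monoidal with right adjoint $\Gamma$.
The identity $P_V\otimes P_{V'}=P_{V\otimes V'}$ extends by colimits to
\[
 (P_V\otimes H)(W)\simeq H(\Hom_k(V,W)).
\]
For a $\V$-category $\cS$, the category $\Ind(\cS^\op)$ is a presentable $\W$-module.
Hence $\cS$ is enriched over $\W$, with
\[
 \sHom(X,Y)(W)=\Hom(X,W\otimes Y).
\]
The map~\eqref{eq:finite} is the value at $W$ of the canonical map
\begin{equation}\label{eq:linear}
 P_V\otimes\sHom(X,Y)\longrightarrow\sHom(V\otimes X,Y),
\end{equation}
which is a transformation of $\W$-enriched functors of $Y$.
Finite objects form a thick subcategory and are preserved by $\V$-linear equivalences.

\begin{lemma}\label{lem:morita}
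Suppose that $G\in\cS$ is finite and that $\cS=\thick\{V\otimes G:V\in\V\}$.
Then the algebra $\sHom(G,G)$ in $\W$ determines $\cS$ as a $\V$-category.
\end{lemma}

\begin{proof}
Acting on $G$ defines a functor $\W\to\Ind(\cS^\op)$ that preserves compact objects.
Its right adjoint therefore preserves colimits.
This adjoint is conservative by the generation hypothesis and is $\W$-linear because~\eqref{eq:linear} is an equivalence for $Y=G$.
By \cite[Proposition~4.8.5.8]{Lurie}, the $\W$-module $\Ind(\cS^\op)$ is the module category of the endomorphism algebra of $G$.
Now pass to compact objects.
\end{proof}

\subsection{The bar filtration}

Let $\mathcal G$ be a class of objects.
An object has \emph{level at most $n$} with respect to $\mathcal G$ if it is a retract of an object with an $n$-step filtration whose graded pieces are finite sums of shifts of objects of $\mathcal G$.
The objects of finite level form $\thick(\mathcal G)$.
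We use the following form of the ghost lemma; compare \cite{Christensen,Rouquier}.

\begin{lemma}\label{lem:ghost}
Let $F_0\to F_1\to\dots\to F_n$ be transformations of exact functors, each of which is zero on every object of $\mathcal G$.
Then their composite is zero on every object of level at most $n$.
\end{lemma}

\begin{proof}
The conclusion passes to retracts.
Consider a triangle $X'\to X\to X''$ with $X'$ of level at most $n-1$ and $X''$ of level at most one.
By naturality, $F_0X\to F_1X\to F_1X''$ is zero, so the first arrow lifts to $F_1X'$.
The map $F_1X'\to F_nX'$ is zero by induction.
\end{proof}

Let $\A$ be locally proper and let $g\in\A$.
Composition defines a cofiber sequence of bimodules
\[
 \ell_g\boxtimes h_g\longrightarrow\Delta_\A\xrightarrow{\ \theta\ }J.
\]
Write $\theta^n:\Delta_\A\to J^n$ for the $n$th tensor power of $\theta$ over $\A$, and put $\Delta_n=\fib(\theta^n)$.
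The maps $J^n\otimes\theta$ make $(\Delta_n)$ a direct system.

\begin{lemma}\label{lem:bar}
The map $h_g\otimes\theta$ is zero.
The functor $J\otimes_\A-$ preserves perfect and pseudo-perfect left modules, and every $\Delta_n$ is a perfect bimodule.
If $g$ generates $\A$, then $\colim_n\Delta_n\simeq\Delta_\A$.
\end{lemma}

\begin{proof}
The first assertion holds because $\A(g,g)\otimes h_g\to h_g$ has a section.
For a left module $N'$, we have $J\otimes_\A N'=\cofib(\ell_g\otimes N'(g)\to N')$, which proves the two preservation statements.
The cofiber of $\Delta_n\to\Delta_{n+1}$ is $(J^n\otimes_\A\ell_g)\boxtimes h_g$ and is therefore perfect.
For every right module $M$, the map $M\to M\otimes_\A J$ is zero after evaluation at $g$.
If $g$ generates, it follows that $\colim_nJ^n=0$.
\end{proof}

\section{Punctures of smooth and proper categories}\label{sec:punctures}

We compare families of morphisms on each puncture with families on the category from which it is formed.

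\subsection{The puncture of a smooth category}

Let $\B$ be smooth.
A right module $M$ is an exact linear functor $\B^\op\to\V$.
For a perfect bimodule $P\in\B^\op\otimes\B$, put
\[
 \sigma_PM=(M\otimes\mathrm{id})(P)\in\V\otimes\B,\qquad \sigma=\sigma_{\Delta_\B}.
\]
If $P=\ell_{b_1}\boxtimes h_{b_2}$, then $\sigma_PM=M(b_1)\boxtimes b_2$.
Hence there are natural equivalences $\alpha_\B\sigma_PM\simeq M\otimes_\B P$ and $\sigma_P(V\otimes M)\simeq V\otimes\sigma_PM$.

\begin{lemma}\label{lem:sigma}
The equivalence $\alpha_\B\sigma\simeq\mathrm{id}$ exhibits $\sigma$ as a fully faithful right adjoint of $\alpha_\B$.
\end{lemma}

\begin{proof}
Checking on representable bimodules $P$, we identify the map induced by $\alpha_\B$ on $\Hom(V\boxtimes b,\sigma_PM)$ with
\[
 \bigl(\Hom_k(V,M)\otimes_\B P\bigr)(b)\longrightarrow\Hom_k\bigl(V,(M\otimes_\B P)(b)\bigr).
\]
For $P=\Delta_\B$ this is the identity of $\Hom_k(V,M(b))$.
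The objects $V\boxtimes b$ generate $\V\otimes\B$, so $\sigma$ is right adjoint to $\alpha_\B$ with invertible counit.
\end{proof}

The right adjoint $\partial:\V\otimes\B\to\K(\B)$ of the inclusion is thus given by the triangle
\begin{equation}\label{eq:boundary}
 \partial x\longrightarrow x\longrightarrow\sigma\alpha_\B x.
\end{equation}
It is $\V$-linear because both $\K(\B)$ and the image of $\sigma$ are stable under the action.
We identify $b\in\B$ with $k\boxtimes b$.
If $\B$ is twisted Calabi--Yau, write $\nu$ for the autoequivalence with $h_{\nu b}=h_b\otimes_\B\Delta_\B^!$.

\begin{lemma}\label{lem:smooth-puncture}
For every $b\in\B$, the object $\partial b$ is finite in $\K(\B)$.
If $\B$ is twisted Calabi--Yau, there is a cofiber sequence, natural in $V$,
\begin{equation}\label{eq:smooth-hom}
 \Hom_k(\B(\nu b',b),V)\longrightarrow V\otimes\B(b,b')\longrightarrow\Hom_{\K(\B)}(\partial b,V\otimes\partial b').
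\end{equation}
\end{lemma}

\begin{proof}
The object $b$ is finite in $\V\otimes\B$: for $X=V'\boxtimes b'$, both sides of~\eqref{eq:finite} are $\Hom_k(V'\otimes V,W)\otimes\B(b',b)$.
For $X\in\K(\B)$, adjunction and linearity give $\Hom(X,W\otimes\partial b)\simeq\Hom(X,W\boxtimes b)$.
Hence $\partial b$ is finite in $\K(\B)$.

By the same adjunction and~\eqref{eq:boundary}, the fiber of the second arrow in~\eqref{eq:smooth-hom} is $\Hom(\sigma h_b,V\boxtimes b')$.
For perfect $P$ there is a natural equivalence
\[
 \Hom(\sigma_Ph_b,V\boxtimes b')\simeq(h_{b'}\otimes_\B P^!)\otimes_\B\Hom_k(h_b,V).
\]
Indeed, for $P=\ell_{b_1}\boxtimes h_{b_2}$ we have $P^!=\ell_{b_2}\boxtimes h_{b_1}$, and both sides are $\Hom_k(\B(b_1,b),V)\otimes\B(b_2,b')$.
Taking $P=\Delta_\B$ proves~\eqref{eq:smooth-hom}.
\end{proof}

\subsection{The puncture of a proper category}

If $\T$ is locally proper and $\A$ is any category, the functor $\A\otimes\T\to\Fun(\T^\op,\A)$ is fully faithful, since both sides are full subcategories of $\Ind(\A\otimes\T)$.
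For $\A=\V$ this is $\alpha_\T$, and we identify $\V\otimes\T$ with its image $\thick\{V\otimes h_t\}$.
The quotient $\cS(\T)$ is an unbounded version of the big singularity category of a ring; compare \cite{Chen}.

Let $\T$ be proper.
Put $\Q(\T)=\PsPerf(\T)/\T$, and write $M^\vee$ for the left module $t\mapsto\Hom_\T(M,h_t)$.

\begin{lemma}\label{lem:proper-puncture}
The functor $\Q(\T)\to\cS(\T)$ is fully faithful.
If $\T$ is Gorenstein and $M,N$ are pseudo-perfect, then $M^\vee$ is pseudo-perfect and there is a cofiber sequence, natural in $V$,
\begin{equation}\label{eq:proper-hom}
 V\otimes(N\otimes_\T M^\vee)\longrightarrow\Hom_\T(M,V\otimes N)\longrightarrow\Hom_{\cS(\T)}(M,V\otimes N).
\end{equation}
\end{lemma}

\begin{proof}
Apply~\eqref{eq:drinfeld} to $\V\otimes\T\subset\D(\T)$.
If $N$ is pseudo-perfect, then $\Hom_\T(W\otimes h_t,N)\simeq W^*\otimes N(t)$.
This says that the right $(\V\otimes\T)$-module $\Hom_\T(-,N)$ is induced from $\T$.
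The tensor product over $\V\otimes\T$ in~\eqref{eq:drinfeld} may therefore be taken over $\T$, which proves full faithfulness.

If $\T$ is Gorenstein and $M$ is pseudo-perfect, then~\eqref{eq:serre} gives $M^\vee(t)\simeq M(S^{-1}t)^*$ and $\Hom_\T(M,W\otimes h_t)\simeq W\otimes M^\vee(t)$.
Thus the left $(\V\otimes\T)$-module $\Hom_\T(M,-)$ is induced from $M^\vee$.
For any target $L$, the first term of~\eqref{eq:drinfeld} is then $L\otimes_\T M^\vee$.
Take $L=V\otimes N$.
\end{proof}

\section{Finite objects on the puncture}\label{sec:finite}

We characterize $\Q(\T)\subset\cS(\T)$ in terms of the action of $\V$.
Following \cite{EfimovInfinity}, we work with modules valued in the Calkin category $\Calk=\V/\Perf(k)$, whose mapping complexes are
\[
 \Calk(V,W)=\cofib(V^*\otimes W\longrightarrow\Hom_k(V,W)).
\]

\subsection{Pseudo-perfect representatives}

\begin{theorem}\label{thm:finite}
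Let $\T$ be proper and pseudo-smooth.
For $Y\in\cS(\T)$, the following are equivalent:
\begin{enumerate}
\item $Y$ is finite.
\item The map~\eqref{eq:finite} is an equivalence for $W=k$ and all $X$ and $V$.
\item $Y$ belongs to $\Q(\T)$.
\end{enumerate}
\end{theorem}

\begin{proof}
The adjoint endofunctors $V\otimes-$ and $\Hom_k(V,-)$ of $\D(\T)$ preserve $\V\otimes\T$, the latter because $\T$ is locally proper.
The adjunction therefore descends to $\cS(\T)$.
For a module $M$, the map~\eqref{eq:finite} is then induced by
\[
 \Hom_k(V,W)\otimes M\longrightarrow\Hom_k(V,W\otimes M).
\]
This map is an equivalence if $M$ is pseudo-perfect, so (iii) implies (i).
Clearly (i) implies (ii).

Assume (ii).
After replacing $Y$ by $Y\oplus Y[1]$, we may represent it by $M\in\D(\T)$.
Let $\overline M\in\Fun(\T^\op,\Calk)\subset\Ind(\Calk\otimes\T)$ be its image.
By (ii) and Yoneda, the $\T$-module
\[
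 Z(V)=\Calk(V,\overline M)=\cofib(V^*\otimes M\longrightarrow\Hom_k(V,M))
\]
belongs to $\V\otimes\T$ for every $V$.
Fix a generator $g$ of $\T$ and use the notation of Lemma~\ref{lem:bar}.
Each $Z(V)$ has finite level with respect to $\{W\otimes h_g:W\in\V\}$.
These levels are bounded by a single integer $n$, because $Z(V_m)$ is a retract of $Z(\bigoplus_mV_m)$ for any sequence $(V_m)$.
Lemma~\ref{lem:ghost}, applied to the transformations $(-)\otimes\theta\otimes J^i$, now gives
\begin{equation}\label{eq:objectwise}
 Z(V)\otimes\theta^n=0\qquad(V\in\Calk).
\end{equation}

We next pass from these separate vanishing statements to one for $\overline M$ itself.
Let $N'$ be a pseudo-perfect left module.
In $\Ind(\Calk)$ we have $\Hom(V,\overline M\otimes_\T N')\simeq Z(V)\otimes_\T N'$.
By~\eqref{eq:objectwise}, the map $\overline M\otimes\theta^n\otimes N'$ is therefore phantom: its composite with every map from a compact object is zero.
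Lemma~\ref{lem:bar} expresses its source as the sequential colimit of the compact objects $X_j=\overline M\otimes_\T\Delta_j\otimes_\T N'$.
A phantom map out of this colimit factors through $\bigoplus_jX_j[1]$ by the telescope triangle, so its composite with any further phantom map vanishes.
The module $J^n\otimes_\T N'$ is again pseudo-perfect, and hence $\overline M\otimes\theta^n\otimes(J^n\otimes_\T N')$ is phantom.
Thus
\[
 \overline M\otimes\theta^{2n}\otimes N'=0
 \qquad\text{for every pseudo-perfect }N'.
\]

Consider the functors $F_i(P)=\overline M\otimes_\T J^{2ni}\otimes_\T P$ from bimodules to $\Ind(\Calk\otimes\T)$, with transformations $F_i\to F_{i+1}$ that insert $\theta^{2n}$ next to $\overline M$.
Applying the last vanishing to $J^{2ni}\otimes_\T N'$, we see that these transformations are zero on every $N'\boxtimes N$ with $N'$ pseudo-perfect.
By pseudo-smoothness, $\Delta_\T$ has some finite level $m$ with respect to these bimodules.
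Lemma~\ref{lem:ghost} gives $\overline M\otimes\theta^{2nm}=0$.
Hence $\overline M$ is a retract of $\overline M\otimes_\T\Delta_{2nm}$, and so
\[
 \overline M\in\Calk\otimes\T=(\V\otimes\T)/\T.
\]

Put $M'=M\oplus M[1]$, and choose $P\in\V\otimes\T$ with an equivalence $\overline P\simeq\overline{M'}$.
The functor $\D(\T)/\T\to\Fun(\T^\op,\Calk)$ induces equivalences on mapping complexes out of objects of $\V\otimes\T$.
Indeed, by~\eqref{eq:drinfeld}, both complexes of maps from $V\otimes h_t$ to $M'$ are $\Calk(V,M'(t))$.
The chosen equivalence therefore lifts to a roof $P\leftarrow P'\to M'$ in $\D(\T)$ whose left arrow has cofiber in $\T$.
Then $P'\in\V\otimes\T$, and $N=\cofib(P'\to M')$ satisfies $\overline N=0$.
Thus $N$ is pseudo-perfect and $M'\simeq N$ in $\cS(\T)$, which proves (iii).
\end{proof}

This proves the first assertion of Theorem~\ref{thm:intro-finite}.
For the second, suppose that $\T\subset\cC$ with $\cC$ smooth and proper.
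The diagonal $\Delta_\T$ is the restriction of $\Delta_\cC\in\thick\{\ell_c\boxtimes h_{c'}\}$, and representable $\cC$-modules restrict to pseudo-perfect modules.
Hence $\T$ is pseudo-smooth.

\subsection{The solid puncture}

We use the following properties of solid Cauchy completion from \cite[\S~3.2]{Gao}.
A Cauchy module is compact, and it is an absolute weighted colimit of representables.
In particular, an enriched transformation that is invertible on representables is invertible on all Cauchy modules.

\begin{proof}[Proof of Corollary~\ref{cor:solid}]
Let $k=\mathbb F_p$ and $\T=\Perf_Z(X)$.
This category has a generator \cite[Theorem~6.8]{Rouquier}, so it is proper, Gorenstein and pseudo-smooth.
Linear duality is a symmetric monoidal exact functor from compact solid $k$-complexes to $\V^\op$.
It sends the free solid module $k[S]^\square$ on a profinite set to the space $C(S,k)$ of locally constant functions.
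Its ind-extension has a lax monoidal right adjoint $\rho$, with $(\rho H)(S)=H(C(S,k))$.
Through $\rho$, every $\V$-category acquires a solid enrichment.
On $\D(\T)$ this is Gao's enrichment of discrete modules, by \cite[Lemma~3.1 and Proposition~3.2]{Gao}.

We obtain an enriched functor $\mathcal H\to\cS(\T)$ that annihilates $\T$, and hence a functor $\mathcal H/\T\to\cS(\T)$.
It is fully faithful, because the fiber of the solid quotient map on morphisms from $M$ to $N$ is the discrete complex $N\otimes_\T M^\vee$ \cite[Lemma~4.3]{Gao}, as in~\eqref{eq:proper-hom}.
Its linear colimit extension from left $(\mathcal H/\T)$-modules to $\Ind(\cS(\T)^\op)$ sends the compact generators $k[S]^\square\otimes\ell_M$ to $C(S,k)\otimes M$.
It therefore sends Cauchy modules into $\cS(\T)^\op$.
Using the duality between left and right Cauchy modules, we obtain an enriched extension
\[
 j:\Cauchy(\mathcal H/\T)\longrightarrow\cS(\T),
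\]
which is fully faithful by absoluteness in each variable.

Fix an object of $\cS(\T)$ and $V\in\V$.
Applying $\rho$ to~\eqref{eq:linear} gives a transformation of solid enriched functors of $Y$.
It is invertible on the objects of $\mathcal H$, which are pseudo-perfect, and hence on the image of $j$.
Point evaluation shows that every object in this image satisfies Theorem~\ref{thm:finite}(ii), so it is a retract of a pseudo-perfect module.

By \cite[Theorem~1.1]{Gao} and \cite[Theorem~2.14]{EfimovInfinity}, restriction to $\T$ identifies the objects of $\Cauchy(\mathcal H)\simeq\Perf(\widehat X_Z)$ with the pseudo-perfect modules.
The resulting functor $\Cauchy(\mathcal H)\to\cS(\T)$ agrees with the one induced by $j\iota_{\mathrm{form}}$, since both are enriched and they agree on $\mathcal H$.
As $j$ is fully faithful, every object in the target of~\eqref{eq:gao} is a retract of an object in the image.
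The functor $\iota_{\mathrm{form}}$ is fully faithful and its source is idempotent complete, so it is an equivalence.
\end{proof}

\section{Smoothness of extensions}\label{sec:smoothness}

In this section $\T\xrightarrow{\iota}\cC\xrightarrow{q}\B$ is an exact sequence with $\T$ proper, $\cC$ locally proper, and $\B$ smooth.
We construct a functor between the two punctures and show that it controls the smoothness of $\cC$.

Let $r:\D(\cC)\to\D(\T)$ and $q^*:\D(\B)\to\D(\cC)$ be restriction, with left adjoints $\iota_!$ and $q_!$.
The functor $\iota_!$ identifies $\D(\T)$ with $\ker q_!$, and there is a triangle
\begin{equation}\label{eq:localization}
 \iota_!r\longrightarrow\mathrm{id}\longrightarrow q^*q_!.
\end{equation}
The quotient $\mathcal E=\D(\cC)/(\V\otimes\T)$ contains both $\cS(\T)$ and $\V\otimes\B=(\V\otimes\cC)/(\V\otimes\T)$ as full subcategories.
The functor $\mathcal E\to\D(\B)$ induced by $q_!$ has kernel $\cS(\T)$ and restricts to $\alpha_\B$.
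Thus $\K(\B)=(\V\otimes\B)\cap\cS(\T)$ in $\mathcal E$, and inclusion defines a fully faithful $\V$-linear functor
\begin{equation}\label{eq:comparison}
 \varphi_\cC:\K(\B)\longrightarrow\cS(\T).
\end{equation}

\begin{theorem}\label{thm:smoothness}
The category $\cC$ is smooth if and only if $\T$ is pseudo-smooth and $\varphi_\cC$ is an equivalence.
In this case $\cC$ is proper and $\mathcal E=\V\otimes\B$.
\end{theorem}

\begin{proof}
Suppose that $\cC$ is smooth, and choose $g$ with $\Delta_\cC\in\thick(\ell_g\boxtimes h_g)$.
Then $h_c\in\thick(\cC(g,c)\otimes h_g)$ for every $c$, so $g$ generates and $\cC$ is proper.
We have seen that $\T$ is then pseudo-smooth.
The functor $\alpha_\cC$ is fully faithful by properness and essentially surjective by Lemma~\ref{lem:sigma}.
Hence $\mathcal E=\V\otimes\B$, and $\varphi_\cC$ is an equivalence.

Conversely, suppose that $\T$ is pseudo-smooth and $\varphi_\cC$ is an equivalence.
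Then $\cS(\T)\subset\V\otimes\B$, so the thick subcategory $\V\otimes\cC\subset\D(\cC)$ contains $\D(\T)$.
Its image in $\D(\cC)/\D(\T)=\D(\B)$ contains the image of $\alpha_\B$ up to retracts, and $\alpha_\B$ is essentially surjective.
Therefore
\begin{equation}\label{eq:regular}
 \D(\cC)=\thick\{V\otimes h_c:V\in\V,\ c\in\cC\}.
\end{equation}

The triangle~\eqref{eq:localization} expresses $\Delta_\cC$ as an extension of two bimodules: the one induced from $\Delta_\T$ and the one restricted from $\Delta_\B$.
Both $\Delta_\T$ and $\Delta_\B$ lie in thick subcategories generated by exterior products, and induction and restriction preserve exterior products.
Hence $\Delta_\cC$ lies in the thick subcategory generated by the bimodules $N'\boxtimes N$, with $N'$ and $N$ arbitrary $\cC$-modules.
By~\eqref{eq:regular} and the identity $N'\boxtimes(V\otimes h_c)=(N'\otimes V)\boxtimes h_c$, we may take $N$ representable.
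Only finitely many representables occur.
Thus, for some $g\in\cC$, the diagonal has finite level $m$ with respect to the bimodules $N'\boxtimes h_g$.

Form the bar filtration for this $g$.
By Lemma~\ref{lem:bar}, the transformations $(-)\otimes\theta\otimes J^i$ vanish on every $N'\boxtimes h_g$.
Lemma~\ref{lem:ghost} gives $\theta^m=0$.
Hence $\Delta_\cC$ is a retract of the perfect bimodule $\Delta_m$.
\end{proof}

\section{Gluing of compactifications}\label{sec:gluing}

We prove that $\cC_\varphi$ is a locally proper extension to which Theorem~\ref{thm:smoothness} applies, and then recover a given crepant compactification from its two ends.

\begin{lemma}\label{lem:crepant}
Let~\eqref{eq:sequence} be a smooth compactification with $\T$ Gorenstein.
If it is crepant, then restriction is an equivalence
\begin{equation}\label{eq:crepant}
 \cC(c,t)\xrightarrow{\ \sim\ }\Hom_\T(rh_c,h_t)\qquad(c\in\cC,\ t\in\T).
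\end{equation}
Conversely, it is crepant if these two complexes are equivalent naturally in $c$.
\end{lemma}

\begin{proof}
By~\eqref{eq:localization} and~\eqref{eq:serre}, the fiber of restriction is $\Hom_\cC(q^*h_{qc},h_t)\simeq\B(qS_\cC^{-1}t,qc)^*$.
This vanishes if $S_\cC^{-1}t\in\T$.
Conversely, a natural equivalence and~\eqref{eq:serre} for $\T$ give $\cC(c,t)\simeq\cC(S_\T^{-1}t,c)^*$.
Thus $S_\cC^{-1}t\simeq S_\T^{-1}t$ for all $t$, and $S_\cC(\T)=\T$.
\end{proof}

\subsection{The glued category}

Fix $(\B,\T,\varphi)$ as in Theorem~\ref{thm:gluing}(i) and put $\cC=\cC_\varphi$.
An object of $\cC$ is a pair $c=(b,M)$ with an equivalence $\varphi\partial b\simeq M$ in $\cS(\T)$.
Define $\iota(t)=(0,h_t)$ and $q(b,M)=b$.
The definition of the fiber product gives
\begin{equation}\label{eq:mixed}
 \cC(\iota t,c)\simeq M(t),\qquad \cC(c,\iota t)\simeq\Hom_\T(M,h_t).
\end{equation}
In particular, $\iota$ is fully faithful and the second projection is $c\mapsto rh_c$.

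\begin{lemma}\label{lem:exact}
The sequence $\T\to\cC\to\B$ is exact.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:smooth-puncture} and linearity of $\varphi$, each $\varphi\partial b$ is finite.
Theorem~\ref{thm:finite} places it in $\Q(\T)$.
Hence $\cC=\B\times_{\Q(\T)}\PsPerf(\T)$, and $b\oplus b[1]$ lifts to $\cC$.
For $c=(b,M)$ and $c'=(b',M')$, the fiber of $\cC(c,c')\to\B(b,b')$ is the fiber of $\Hom_\T(M,M')\to\Q(\T)(M,M')$.
By~\eqref{eq:drinfeld} and~\eqref{eq:mixed}, composition identifies this fiber with $\cC(\iota-,c')\otimes_\T\cC(c,\iota-)$.
Thus $\cC/\T\to\B$ is fully faithful, and it is surjective up to retracts.
\end{proof}

\begin{lemma}\label{lem:proper}
The category $\cC$ is locally proper.
\end{lemma}

\begin{proof}
Fix $c=(b,M)$ and $c'=(b',M')$.
Linearity of $\varphi$ identifies the last terms of~\eqref{eq:smooth-hom} and~\eqref{eq:proper-hom}, naturally in $V$.
Define
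\[
 H(V)=\bigl(V\otimes\B(b,b')\bigr)\times_{\Hom_{\cS(\T)}(M,V\otimes M')}\Hom_\T(M,V\otimes M'),
\]
so that $H(k)=\cC(c,c')$.
Lemmas~\ref{lem:proper-puncture} and~\ref{lem:smooth-puncture} compute the fibers of the two projections:
\begin{align*}
 V\otimes(M'\otimes_\T M^\vee)&\longrightarrow H(V)\longrightarrow V\otimes\B(b,b'),\\
 \Hom_k(\B(\nu b',b),V)&\longrightarrow H(V)\longrightarrow\Hom_\T(M,V\otimes M').
\end{align*}
The first sequence shows that $H$ preserves colimits.
The second shows that it preserves limits, since $M'$ is pseudo-perfect.
By the adjoint functor theorem, $H\simeq\Hom_k(L,-)$ for some complex $L$, and $L$ is compact because $H$ preserves colimits.
Therefore $H(k)=L^*$ is perfect.
\end{proof}

\begin{lemma}\label{lem:recover}
There is a $\V$-linear equivalence of functors $\varphi_\cC\simeq\varphi$.
\end{lemma}

\begin{proof}
The two $\V$-linear functors $r\alpha_\cC$ and $\varphi\partial(\mathrm{id}\otimes q)$ from $\V\otimes\cC$ to $\cS(\T)$ agree on $\cC$, by the definition of the fiber product.
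Since $\V\otimes\cC$ is the free $\V$-category on $\cC$, they are equivalent.
Let $\mathcal X=(\V\otimes\cC)\cap\D(\T)$.
This is the preimage of $\K(\B)$, so $\mathcal X/(\V\otimes\T)=\K(\B)$.
On $\mathcal X$, the functor $r\alpha_\cC$ is the inclusion into $\D(\T)$ and induces $\varphi_\cC$ on the quotient.
The other functor induces $\varphi$, because $\partial$ is the identity on $\K(\B)$.
\end{proof}

\subsection{Existence and uniqueness}

\begin{proof}[Proof of Theorem~\ref{thm:gluing}]
By Lemmas~\ref{lem:exact}--\ref{lem:recover} and Theorem~\ref{thm:smoothness}, the category $\cC_\varphi$ is a smooth compactification of $\B$ with kernel $\T$.
It is crepant by~\eqref{eq:mixed} and Lemma~\ref{lem:crepant}.
This proves (i).
Lemma~\ref{lem:recover} also shows that $\cC_\varphi$, with its subcategory $\T$, determines the triple.

Now let~\eqref{eq:sequence} be any crepant compactification.
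The restriction of $S_\cC$ makes $\T$ Gorenstein.
The diagonal $\Delta_\B$ is obtained from $\Delta_\cC$ by extension of scalars on both sides.
Hence $\B$ is smooth, and $\Delta_\B^!$ is obtained in the same way from $\Delta_\cC^!$, the kernel of $S_\cC^{-1}$.
It is thus the kernel of $q_!S_\cC^{-1}q^*$, which is the autoequivalence induced by $S_\cC^{-1}$ on the quotient.
So $\B$ is twisted Calabi--Yau.
By Theorem~\ref{thm:smoothness}, $\T$ is pseudo-smooth and $\varphi=\varphi_\cC$ is an equivalence.

For $c\in\cC$, consider the image of the triangle $\iota_!rh_c\to h_c\to q^*h_{qc}$ in $\mathcal E=\V\otimes\B$.
Its first term lies in $\cS(\T)=\K(\B)$.
Its last term is right orthogonal to this subcategory, since it is right orthogonal to $\D(\T)\supset\V\otimes\T$ in $\D(\cC)$.
The triangle is therefore~\eqref{eq:boundary}, and $\varphi\partial(qc)\simeq rh_c$ naturally in $c$.
We obtain a functor
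\[
 \cC\longrightarrow\cC_\varphi,\qquad c\longmapsto(qc,rh_c),
\]
that induces the identity on $\T$ and on $\B$.
By~\eqref{eq:crepant} and~\eqref{eq:mixed}, it induces equivalences on $\cC(t,c)$ and $\cC(c,t)$ for $t\in\T$.
Comparing the sequences~\eqref{eq:drinfeld} for the two extensions shows that it is fully faithful.
Its image is a thick subcategory containing $\T$ whose quotient by $\T$ is all of $\B$, so it is an equivalence.
\end{proof}

Corollary~\ref{cor:local} follows by composing $\varphi$ with the given equivalence of punctures.

\section{Singularity categories and resolutions}\label{sec:resolutions}

In this section $k$ is a field.
We show that under a boundedness condition the dg category $\Q(\T)$ determines the $\V$-category $\cS(\T)$.

Call a complex \emph{admissible} if it is bounded above and has finite-dimensional cohomology in each degree.
Let $\W_0\subset\W$ be the thick subcategory generated by $\delta U$ and $P_U$ for admissible $U$.
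The lax monoidal structure of $\Gamma$ defines maps
\begin{equation}\label{eq:multi}
 \Hom_\W(H_1\otimes\dots\otimes H_n,H)\longrightarrow\Hom_k(\Gamma H_1\otimes\dots\otimes\Gamma H_n,\Gamma H).
\end{equation}

\begin{lemma}\label{lem:automatic}
The map~\eqref{eq:multi} is an equivalence for $n\geq0$ and $H_1,\dots,H_n,H\in\W_0$.
Consequently $\Gamma$ is fully faithful on algebras whose underlying objects lie in $\W_0$.
\end{lemma}

\begin{proof}
By exactness we may assume that all the objects are among the generators.
A factor $H_i=\delta U$ can be removed, since inserting it applies $\Hom_k(U,-)$ to both sides.
If $U$ and $U'$ are admissible, then so is $U\otimes U'$, and $U^*\otimes U'^*\simeq(U\otimes U')^*$.
The remaining factors therefore combine to a single $P_U$, with $U=k$ if there are none.
The map is now $H(U)\to\Hom_k(U^*,H(k))$.
For $H=\delta U'$ it is $U\otimes U'\to\Hom_k(U^*,U')$, which is an equivalence because only finitely many finite-dimensional terms contribute in each degree.
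For $H=P_{U'}$ it is $\Hom_k(U',U)\to\Hom_k(U^*,U'^*)$, which is an equivalence because $U\simeq U^{**}$.
Thus $\Gamma$ is fully faithful on the full suboperad spanned by $\W_0$, and hence on its algebras.
\end{proof}

\begin{proposition}\label{prop:upgrade}
Let $\T$ and $\T'$ be proper, Gorenstein and pseudo-smooth.
Suppose that, over each of them, the mapping complexes between pseudo-perfect modules are bounded below and have finite-dimensional cohomology in each degree.
Then a dg equivalence $\Q(\T)\simeq\Q(\T')$ induces a $\V$-linear equivalence $\cS(\T)\simeq\cS(\T')$.
\end{proposition}

\begin{proof}
For pseudo-perfect $M,N$, the sequence~\eqref{eq:proper-hom} reads
\[
 \sHom_{\cS(\T)}(M,N)\simeq\cofib(\delta U\longrightarrow P_{U'}),\qquad U=N\otimes_\T M^\vee,\quad U'=M\otimes_\T N^*.
\]
The duals of $U$ and $U'$ are $\Hom_\T(N,(M^\vee)^*)$ and $\Hom_\T(M,N)$, so both are admissible.
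All enriched mapping objects of $\Q(\T)$ therefore lie in $\W_0$.

Choose pseudo-perfect modules with $\Delta_\T\in\thick(N'\boxtimes N)$.
Every module $L$ then lies in $\thick((L\otimes_\T N')\otimes N)$, so the objects $V\otimes N$ generate $\cS(\T)$.
The same holds for $\T'$.
Taking a direct sum, we find corresponding objects $G\in\Q(\T)$ and $G'\in\Q(\T')$ that generate the two $\V$-categories.
They are finite by Theorem~\ref{thm:finite}.
Lemma~\ref{lem:automatic} lifts the equivalence of their dg endomorphism algebras to an equivalence of algebras in $\W$, and Lemma~\ref{lem:morita} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:resolutions}]
The category $\T=\Perf(X)$ is proper, and tensoring with the dualizing complex is a Serre autoequivalence.
We have $\PsPerf(\T)=\D^b_{\mathrm{coh}}(X)$ \cite{BZNP}.
Thus $\Q(\T)$ is the idempotent-complete dg singularity category, and the boundedness hypothesis of Proposition~\ref{prop:upgrade} holds.

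Pseudo-smoothness follows because exterior products of coherent complexes generate $\D^b_{\mathrm{coh}}(X\times X)$ \cite[\S~6]{Lunts}.
To recall the reason, let $Z,Z'\subset X$ be integral closed subschemes.
Since $k$ is perfect, they have smooth dense affine open subsets, and the structure sheaf generates the coherent complexes on the product of these subsets.
Localization, d\'evissage and noetherian induction on the pair $(Z,Z')$ give the assertion.

For a finite-dimensional Iwanaga--Gorenstein algebra, the Nakayama functor is a Serre autoequivalence.
The pseudo-perfect modules form the bounded derived category of finite-dimensional modules, so the boundedness hypothesis again holds.
The radical filtration proves pseudo-smoothness, because the semisimple quotient is separable.

By Lemma~\ref{lem:crepant}, a categorical resolution is weakly crepant exactly when its image is Serre invariant.
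Proposition~\ref{prop:upgrade} and Corollary~\ref{cor:local}(ii) give the required bijection and identify the quotients $\B$.
Under~\eqref{eq:glued}, the functor $\pi_*$ is the second projection.
Its kernel is therefore $\ker(\partial:\B\to\K(\B))$, which depends only on $\B$.
\end{proof}

Since $S_\cC$ preserves $\T$, it preserves $\ker\pi_*=\T^\perp$ and restricts to its Serre functor.
The equivalence of kernels consequently takes spherical objects of one resolution to spherical objects of the other.

\section{Examples}\label{sec:examples}

The first example transports resolutions between different dimensions.
The other two show what fails if linearity or pseudo-smoothness is omitted from Theorem~\ref{thm:gluing}.

\subsection{Resolutions in different dimensions}

\begin{example}\label{ex:ade}
Let $Y$ be a complex projective scheme with rational isolated hypersurface singularities $f_1,\dots,f_s$ and a crepant resolution $\pi:\widetilde Y\to Y$.
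Let $X$ be any complex projective variety whose singularities are formally
\[
 f_i+u_1v_1+\dots+u_nv_n\qquad(1\leq i\leq s).
\]
The idempotent-complete singularity categories are the sums of those of the completed local rings \cite{Orlov,Dyckerhoff}.
They are therefore dg equivalent by Kn\"orrer periodicity \cite{Knorrer}.
Theorem~\ref{thm:resolutions} produces a weakly crepant categorical resolution of $X$ whose kernel is equivalent to $\ker\pi_*\subset\Perf(\widetilde Y)$.

In particular, let $X$ have even dimension at least two and only simple singularities.
Take for $Y$ a disjoint union of projective surfaces with the corresponding Kleinian singularities, and let $\pi$ be the minimal resolution.
The kernel of $\pi_*$ is generated by the sheaves $\mathcal O_E(-1)$ on the exceptional curves.
Thus $X$ has a weakly crepant categorical resolution whose kernel is generated by $2$-spherical objects, forming one Dynkin configuration of the appropriate type for each singular point.
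\end{example}

\subsection{An equivalence that does not respect families}

\begin{example}
Let $k$ be a field and $\T=\Perf(k[\epsilon]/\epsilon^2)$, with $|\epsilon|=0$.
This category is Gorenstein and pseudo-smooth.
We have $\PsPerf(\T)=\Perf(k[x])$ and $\Q(\T)=\Perf(k[x^{\pm1}])$, where $k[x]$ is the free associative algebra on a generator of degree one.
Take $\B=\Perf(k[x])$, which is smooth and twisted Calabi--Yau, with free generator $b$.
The functor $\partial$ annihilates the finite-dimensional module $\cofib(x)$, and~\eqref{eq:smooth-hom} then identifies the endomorphism algebra of $\partial b$ with $k[x^{\pm1}]$.
Hence $\thick(\partial b)\simeq\Q(\T)$ as dg categories.

The fiber product along this equivalence contains an object with endomorphism algebra $k[x]\times_{k[x^{\pm1}]}k[x]$, so it is not locally proper.
The enrichment detects the problem.
The positive powers of $x$ lie in the discrete term of~\eqref{eq:smooth-hom}, whereas in~\eqref{eq:proper-hom} they lie in the pro-perfect term.
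Coefficients concentrated in degree zero cannot see this difference, because each cohomology group is finite-dimensional.
This is why we allow all of $\D(k)$ as coefficients.
\end{example}

\subsection{An inseparable point}

\begin{example}
Let $k'/k$ be a nontrivial finite purely inseparable field extension, and put $\T=\Perf(k')$ and $\B=0$.
Every complex of $k'$-vector spaces has the form $V\otimes_kk'$, so both punctures vanish.
The category $\T$ is proper and Gorenstein, and the glued category is $\T$ itself, which is not smooth over $k$.
Thus pseudo-smoothness does not follow from the other hypotheses of Theorem~\ref{thm:gluing}.
\end{example}

\begin{thebibliography}{BZNP17}

\bibitem[Art70]{Artin} M.~Artin, \emph{Algebraization of formal moduli II. Existence of modifications}, Ann. of Math. \textbf{91} (1970), 88--135.

\bibitem[BL95]{BL} A.~Beauville and Y.~Laszlo, \emph{Un lemme de descente}, C. R. Acad. Sci. Paris S\'er. I \textbf{320} (1995), 335--340.

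\bibitem[BZNP17]{BZNP} D.~Ben-Zvi, D.~Nadler, and A.~Preygel, \emph{Integral transforms for coherent sheaves}, J. Eur. Math. Soc. \textbf{19} (2017).

\bibitem[BK11]{BK} I.~Burban and M.~Kalck, \emph{Relative singularity category of a non-commutative resolution of singularities}, arXiv:1103.3936.

\bibitem[C+22]{Cattani} W.~Cattani, F.~Giovenzana, S.~Liu, P.~Magni, L.~Martinelli, L.~Pertusi, and J.~Song, \emph{Kernels of categorical resolutions of nodal singularities}, arXiv:2209.12853.

\bibitem[Che11]{Chen} X.-W.~Chen, \emph{Relative singularity categories and Gorenstein-projective modules}, Math. Nachr. \textbf{284} (2011).

\bibitem[Chr98]{Christensen} J.~D.~Christensen, \emph{Ideals in triangulated categories: phantoms, ghosts and skeleta}, Adv. Math. \textbf{136} (1998), 284--339.

\bibitem[Cro26]{Crossley} C.~Crossley, \emph{Odd Kn\"orrer periodicity as a double cover}, arXiv:2605.27614.

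\bibitem[Dri04]{Drinfeld} V.~Drinfeld, \emph{DG quotients of DG categories}, J. Algebra \textbf{272} (2004), 643--691.

\bibitem[Dyc11]{Dyckerhoff} T.~Dyckerhoff, \emph{Compact generators in categories of matrix factorizations}, Duke Math. J. \textbf{159} (2011), 223--274.

\bibitem[Efi13]{EfimovFinite} A.~I.~Efimov, \emph{Homotopy finiteness of some DG categories from algebraic geometry}, arXiv:1308.0135.

\bibitem[Efi17]{EfimovInfinity} A.~I.~Efimov, \emph{Categorical formal punctured neighborhood of infinity, I}, arXiv:1711.00756.

\bibitem[Efi18]{EfimovHodge} A.~I.~Efimov, \emph{Categorical smooth compactifications and generalized Hodge-to-de Rham degeneration}, arXiv:1805.09283.

\bibitem[Fie24]{Fietz} C.~Fietz, \emph{Categorical resolutions of cuspidal singularities}, arXiv:2411.19380.

\bibitem[GGV22]{GGV} S.~Ganatra, Y.~Gao, and S.~Venkatesh, \emph{Rabinowitz Fukaya categories and the categorical formal punctured neighborhood of infinity}, preprint, 2022.

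\bibitem[Gao26]{Gao} Y.~Gao, \emph{Solid categorical completion and Serre duality}, arXiv:2611.39426.

\bibitem[GG26]{GaoGao} Y.~Gao and Z.~Gao, \emph{Koszul duality for boundary categories}, arXiv:2611.02080.

\bibitem[HPV16]{HPV} B.~Hennion, M.~Porta, and G.~Vezzosi, \emph{Formal gluing along non-linear flags}, preprint, 2016.

\bibitem[KY12]{KY} M.~Kalck and D.~Yang, \emph{Relative singularity categories I: Auslander resolutions}, arXiv:1205.1008.

\bibitem[Kn\"o87]{Knorrer} H.~Kn\"orrer, \emph{Cohen--Macaulay modules on hypersurface singularities I}, Invent. Math. \textbf{88} (1987), 153--164.

\bibitem[Kuz08]{Kuznetsov} A.~Kuznetsov, \emph{Lefschetz decompositions and categorical resolutions of singularities}, Selecta Math. \textbf{13} (2008), 661--696.

\bibitem[KS22]{KS} A.~Kuznetsov and E.~Shinder, \emph{Categorical absorptions of singularities and degenerations}, arXiv:2207.06477.

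\bibitem[Lun09]{Lunts} V.~A.~Lunts, \emph{Categorical resolution of singularities}, arXiv:0905.4566.

\bibitem[Lur17]{Lurie} J.~Lurie, \emph{Higher Algebra}, 2017.

\bibitem[Orl11]{Orlov} D.~Orlov, \emph{Formal completions and idempotent completions of triangulated categories of singularities}, Adv. Math. \textbf{226} (2011), 206--217.

\bibitem[Rou08]{Rouquier} R.~Rouquier, \emph{Dimensions of triangulated categories}, J. K-Theory \textbf{1} (2008), 193--256.

\end{thebibliography}
\end{document}
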